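\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[plainpages=false]{hyperref}
\numberwithin{equation}{section}

\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Corollary}[Theorem]{Corollary}

\newcommand{\R}{\mathbb R}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\Sch}{\operatorname{Sch}}

\title[Continuity estimates for $\sigma_k$ equations]{Continuity estimates for the gradient of solutions to the $\sigma_k$-Yamabe and augmented Hessian equations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\noindent{\bf Abstract}:
We study the interior regularity of strictly regular augmented $k$-Hessian equations, including the prescribed $\sigma_k$-curvature equation, when the right-hand side is not differentiable. For all $2\le k\le n$ we prove the optimal $C^{1,1/(2k-1)}$ estimate for bounded right-hand sides, a continuity estimate for the gradient for positive continuous ones, and the $C^{2,\alpha}$ estimate for positive $C^\alpha$ ones. The estimates hold for Lipschitz viscosity solutions. As a consequence, continuous entire viscosity solutions of the $\sigma_k$-Yamabe equation are standard bubbles.

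\vskip10pt
\noindent{\bf Key Words:} Schauder estimate, $\sigma_k$-curvature, augmented Hessian equation, viscosity solution.

\vskip10pt
\noindent{\bf AMS Mathematics Subject Classification}: 35J60, 35B65, 35D40, 53C18.

\section{Introduction}

This paper is concerned with interior estimates for the augmented Hessian equation
\begin{equation}\label{eq}
\sigma_k\big(g^{-1}[D^2u-A(x,u,Du)]\big)=f\quad\text{ in }B_1\subset\R^n,\qquad 2\le k\le n.
\end{equation}
Here $\sigma_k$ is the $k$-th elementary symmetric function of the eigenvalues, $g$ is a Riemannian metric and $A$ is a symmetric matrix. We will estimate the modulus of continuity of $Du$, first by $\sup f$ and then by the modulus of continuity of $\log f$. This leads to the interior Schauder estimate for \eqref{eq}.

The main example comes from conformal geometry \cite{V,CGY}. For $n\ge3$, the metric $e^{-2u}g$ has $\sigma_k$-curvature $K$ when
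\begin{equation}\label{conf}
\sigma_k\Big(g^{-1}\big[\nabla^2u+du\otimes du-\tfrac12|\nabla u|^2g+\Sch_g\big]\Big)=Ke^{-2ku},
\end{equation}
where $\Sch_g$ is the Schouten tensor. Local first and second derivative estimates for \eqref{conf} were proved by Guan and Wang \cite{GW}, and extended by Chen \cite{Ch} and Li \cite{Li}, among others. For \eqref{eq} see Jiang and Trudinger \cite{JT}. These second derivative estimates differentiate the equation twice, so they need a $C^{1,1}$ right-hand side and a solution which is already regular. Duncan and Nguyen \cite{DN} treated $W^{2,p}$ solutions with large $p$ on Euclidean domains. Li, Nguyen and Wang proved that continuous viscosity solutions of the Euclidean equation with $K=1$ are locally Lipschitz \cite{LNW1}. They classified the entire ones under the extra assumption that they are $C^{1,1}_{loc}$, or limits of $C^{1,1}$ solutions \cite{LNW2}.

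Rough right-hand sides are well understood when $k=n$ and $A$ comes from a cost function satisfying the strict condition of Ma, Trudinger and Wang \cite{MTW}. Loeper \cite{Lo} proved a $C^{1,\alpha}$ estimate for bounded $f$, Liu \cite{Liu} found the optimal exponent $1/(2n-1)$, and Liu, Trudinger and Wang \cite{LTW} proved the $C^{2,\alpha}$ estimate. Their proofs rest on generalized convexity, which is not available for $k<n$. To our knowledge, the corresponding questions for $2\le k<n$ have remained open, also for \eqref{conf}. When $A=0$ and $k\ge3$, purely interior second derivative estimates are false \cite{U}. For $A=0$, Hung, Liu and Trudinger \cite{HLT} recently obtained interior Hessian bounds with Dini data for the quadratic Hessian equation and gave a new proof of the Monge-Amp\`ere estimate, and Lyu \cite{Ly} proved global Schauder estimates for the $k$-Hessian Dirichlet problem.

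Theorem \ref{T2} is an analogue of the continuity estimate of Jian and Zhu \cite{JZ} for the Monge-Amp\`ere equation with natural boundary condition, which builds on \cite{W,JW}. Their key idea is that, from one dyadic scale to the next, the second derivatives grow at most by a factor $1+\theta\mu_j$, where $\mu_j$ is essentially the oscillation of $\log f$. These factors can be multiplied whether or not $\sum\mu_j$ converges. Equation \eqref{eq} has no sections on which to run that iteration. We solve a differential equation $-t\varphi''=\vartheta\varphi'$ instead, and use $\varphi$ as a barrier for the height of the chords of the solution. Maximum principles with three points go back to Korevaar \cite{Ko} and Ishii and Lions \cite{IL}, and their use for Hessian bounds with Dini data is due to \cite{HLT}. The new points here are a weight depending only on the product of the two parts of the chord, and a quadratic gain drawn from $A$. This gain localizes the argument for every $k$ and gives the optimal exponent.

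To state the results we fix some notation. The modulus of continuity of $F\in C(\overline B_1)$ is
$$w_F(r)=\sup\{|F(x)-F(y)|:\ x,y\in\overline B_1,\ |x-y|\le r\}.$$
We assume that
\begin{equation}\label{H1}
g\in C^2(\overline B_1)\text{ is positive definite},\qquad A\in C^2(\overline B_1\times\R\times\R^n);
\end{equation}
that $A=A(x,z,p)$ is {\sl strictly regular}, that is,
\begin{equation}\label{H2}
D_{p_lp_m}A_{ij}\,\xi_i\xi_j\eta_l\eta_m>0\quad\text{ for all unit vectors }\xi\perp\eta;
\end{equation}
and that for some $\ell>0$,
\begin{equation}\label{H3}
|u(x)|\le\ell,\qquad |u(x)-u(y)|\le\ell|x-y|,\qquad\forall x,y\in\overline B_1.
\end{equation}
In local coordinates, \eqref{conf} satisfies \eqref{H2}, the left-hand side being $|\xi|_g^2|\eta|_g^2$. A constant is called {\sl universal} if it depends only on $n,k,\ell$, the $C^2$ norms of $g$ and $g^{-1}$, and the $C^2$ norm of $A$ and the minimum in \eqref{H2} over $\{|z|,|p|\le\ell\}$.

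Let $\Gamma_k$ be the cone of symmetric matrices with $\sigma_1,\dots,\sigma_k>0$. For $U\in C^2$ put
$$W[U]=g^{-1/2}[D^2U-A(x,U,DU)]g^{-1/2}.$$
Given continuous $f_\pm\ge0$, we say that $f_-\le\sigma_k(W[u])\le f_+$ {\sl in the viscosity sense} if the following hold at every $x\in B_1$.
\begin{itemize}
\item If $U$ touches $u$ from above at $x$, then $W[U]\in\overline\Gamma_k$ and $\sigma_k(W[U])\ge f_-$ at $x$.
\item If $U$ touches $u$ from below at $x$ and $W[U](x)\in\Gamma_k$, then $\sigma_k(W[U])\le f_+$ at $x$.
\end{itemize}
A viscosity solution of \eqref{eq} is the case $f_\pm=f$. If $f$ depends on $(x,z,p)$, it is evaluated at $(x,U,DU)$. Classical solutions with $W[u]\in\overline\Gamma_k$ are viscosity solutions. Throughout the paper,
$$\beta=\frac1{2k-1}.$$

\begin{Theorem}\label{T1}
Assume \eqref{H1}-\eqref{H3}, and let $0\le\sigma_k(W[u])\le\Lambda$ in the viscosity sense. Then $u\in C^1(B_{1/2})$ and
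$$|Du(x)-Du(y)|\le C|x-y|^{\beta},\qquad\forall x,y\in B_{1/2},$$
where $C$ depends only on $\Lambda$ and universal constants.
\end{Theorem}

\begin{Theorem}\label{T2}
Assume \eqref{H1}-\eqref{H3}, and let $u$ be a viscosity solution of \eqref{eq} with $0<f\in C(\overline B_1)$. Then
\begin{equation}\label{main}
|Du(x)-Du(y)|\le Cd\,e^{2\theta\psi(d)},\qquad\forall x,y\in B_{1/2},
\end{equation}
where $d=|x-y|$ and $\psi(d)=\int_d^1\frac{w_{\log f}(r)}r\,dr$. The constant $\theta>0$ is universal, and $C$ depends only on universal constants and a modulus of continuity of $\log f$.
\end{Theorem}

\begin{Corollary}\label{C1}
Assume \eqref{H1}-\eqref{H3}, and let $u$ be a viscosity solution of \eqref{eq}.
\begin{enumerate}
\item If $0<f\in C(\overline B_1)$, then $u\in C^{1,\alpha}(B_{1/2})$ for all $\alpha<1$. If $w_{\log f}(r)\le\frac1{2\theta|\log r|}$ for small $r$, then $Du$ is log-Lipschitz in $B_{1/2}$. If $\psi(0)<\infty$, then $u\in C^{1,1}(B_{1/2})$.
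\item If $f=f(x,z,p)$ is positive and $C^\alpha$, $0<\alpha<1$, then
$$\|u\|_{C^{2,\alpha}(B_{1/2})}\le C,$$
where $C$ depends only on $n,k,\ell,g,A,\alpha$ and the $C^\alpha$ norm of $\log f$ on $\{|z|,|p|\le\ell\}$. If moreover $g,A,f$ are smooth, then $u$ is smooth in $B_1$.
\end{enumerate}
\end{Corollary}

For the conformal equation no gradient bound has to be assumed. As in \cite{GW}, a one-sided bound for $u$ is enough.

\begin{Theorem}\label{T3}
Let $n\ge3$, let $g$ be smooth on $\overline B_1$, and let $K\ge0$ be continuous. Let $u$ be a locally Lipschitz viscosity solution of \eqref{conf} in $B_1$ with $Ke^{-2ku}\le\Lambda$. Then
$$\|Du\|_{C^\beta(B_{1/2})}\le C(n,k,g,\Lambda).$$
If $K>0$ and $\log K\in C^\alpha(B_1)$, $0<\alpha<1$, then $u\in C^{2,\alpha}_{loc}(B_1)$ and
$$\sup_{B_{1/2}}|D^2u|\le C(n,k,g,\Lambda,\alpha,[\log K]_{C^\alpha}).$$
\end{Theorem}

The next corollary removes the regularity assumption of \cite{LNW2} for the operator $\sigma_k$. It also extends the existence theorem of Gursky and Viaclovsky \cite{GV} to H\"older data.

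\begin{Corollary}\label{C2}
Let $n\ge3$.
\begin{enumerate}
\item Every continuous viscosity solution of \eqref{conf} on Euclidean $\R^n$ with $K=1$ has the form $e^u=a+b|x-\bar x|^2$, where $a,b>0$ and $\binom nk(2ab)^k=1$.
\item Let $(\mathcal M,g)$ be a smooth closed connected manifold, not conformally equivalent to the round sphere, with $\Sch_g\in\Gamma_k$ and $k>n/2$. For every positive $K\in C^\alpha(\mathcal M)$, $0<\alpha<1$, equation \eqref{conf} has a solution $u\in C^{2,\alpha}(\mathcal M)$ with $W[u]\in\Gamma_k$.
\end{enumerate}
\end{Corollary}

The exponent $\beta$ is optimal for every $k$ and $n$. The estimates of Theorems \ref{T1} and \ref{T3} fail for any larger exponent, even for smooth conformally flat metrics with $K>0$. An example is given in Section 4.3.

Section 2 collects some properties of $\sigma_k$ and a lemma on second differences. In Section 3 we reduce Theorems \ref{T1} and \ref{T2} to Theorem \ref{T4}, introduce the weights, prove a comparison lemma, and then prove Theorem \ref{T4}. Section 4 contains the remaining proofs and the example.

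\section{Basic properties}

Recall that $\Gamma_k$ is an open convex cone containing the positive definite matrices, and that $\sigma_k=0$ on $\partial\Gamma_k$. The functions $\sigma_k^{1/k}$ and $(\sigma_k/\sigma_1)^{1/(k-1)}$ are concave on $\Gamma_k$, and do not decrease when a nonnegative matrix is added. See \cite{CNS,T}. We need three inequalities:
\begin{align}
|W|&\le\tr W &&\text{for }W\in\overline\Gamma_k,\label{P1}\\
\sigma_k(W+\delta I)&\ge\delta^{k-1}\tr W &&\text{for }W\in\overline\Gamma_k,\ \delta\ge0,\label{P2}\\
\sigma_k(W+P)&\ge\sigma_k(W)\Big(1+\frac{\tr P}{\tr W}\Big) &&\text{for }W\in\Gamma_k,\ P\ge0.\label{P3}
\end{align}
The first follows from $(\tr W)^2-|W|^2=2\sigma_2(W)\ge0$. The second follows from $\sigma_k(W+\delta I)=\sum_{j=0}^k\binom{n-j}{k-j}\delta^{k-j}\sigma_j(W)$. The third is the monotonicity of $\sigma_k/\sigma_1$.

For subsolutions, an upper bound on second differences controls the gradient.

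\begin{Lemma}\label{L1}
Let $m:(0,1]\to(0,\infty)$ be such that $m(1)\ge1$, $m(s)/s$ is nonincreasing and $m(s)/s^\beta$ is nondecreasing. Suppose that $v$ is $C_0$-Lipschitz in $B_1$, that $\tr(g^{-1}D^2v)\ge-C_0$ in the viscosity sense, and that
\begin{equation}\label{sd}
v(x+e)+v(x-e)-2v(x)\le C_0|e|\,m(|e|)\quad\text{ for }x\in B_{3/4},\ 0<|e|\le\tfrac18.
\end{equation}
Then $v\in C^1(B_{1/2})$ and $|Dv(x)-Dv(y)|\le Cm(|x-y|)$ in $B_{1/2}$. Here $C$ depends only on $n,\beta,C_0$ and the ellipticity of $g$.
\end{Lemma}

\begin{proof}
Let $x\in B_{1/2}$ be a point of differentiability of $v$, and let $\tilde v$ be $v$ minus its tangent plane at $x$. For $|e|\le1/8$, \eqref{sd} gives
$$\tilde v(x+e)\le2\tilde v(x+e/2)+C_0|e|\,m(|e|/2).$$
We iterate this and use $2^j\tilde v(x+2^{-j}e)\to0$ to get
$$\tilde v(x+e)\le C_0|e|\sum_{j\ge1}m(2^{-j}|e|)\le C|e|\,m(|e|).$$
Let $s\le1/64$. For a suitable $C_1$, the function $q=C_1sm(s)-\tilde v$ is nonnegative in $B_{8s}(x)$. It satisfies $\tr(g^{-1}D^2q)\le C_0$ and $q(x)=C_1sm(s)$. Since $s^2\le sm(s)$, the weak Harnack inequality \cite[Theorem 4.8]{CC} gives $C_2$ such that
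$$|\{q>C_2sm(s)\}\cap B_{4s}(x)|<\tfrac12|B_s|.$$
So for every $y\in B_{2s}(x)$ there is $e\in B_s$ with $q(y\pm e)\le C_2sm(s)$. By \eqref{sd},
$$2q(y)\le q(y+e)+q(y-e)+C_0sm(s).$$
Hence $|\tilde v|\le Csm(s)$ in $B_{2s}(x)$.

If $x,y\in B_{1/2}$ are points of differentiability at distance $s\le1/64$, their tangent planes therefore differ by at most $Csm(s)$ on $B_s(x)$. Thus $|Dv(x)-Dv(y)|\le Cm(s)$. For $s>1/64$ this follows from the Lipschitz bound. As $v$ is Lipschitz and differentiable almost everywhere, the lemma follows.
\end{proof}

\section{Interior estimates}

In this section $c$ and $C$ denote positive universal constants, unless stated otherwise. We first change the unknown so that \eqref{H2} becomes uniform convexity in $p$. Splitting $\eta$ into its components along and orthogonal to $\xi$, we see from \eqref{H2} that for $|z|,|p|\le\ell$,
\begin{equation}\label{reg}
D_{p_lp_m}A_{ij}\,\xi_i\xi_j\eta_l\eta_m\ge c|\xi|^2|\eta|^2-2N(\xi\cdot\eta)^2,\qquad\forall\xi,\eta\in\R^n,
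\end{equation}
with a universal $N\ge1$. Let $v=e^{Nu}$ and $S=g^{-1/2}$. For \eqref{conf} and $N=1$, this is the familiar way of writing the metric as $v^{-2}g$. A direct computation gives
$$Nv\,W[u]=SD^2v\,S-H(x,v,Dv)=:\mathcal W[v],$$
where
$$H(x,z,p)=S(x)\Big[\frac{p\otimes p}z+NzA\Big(x,\frac{\log z}N,\frac p{Nz}\Big)\Big]S(x).$$
If a test function with gradient $p$ touches $v$ at $x\in B_1$, then $(x,v(x),p)$ lies in the compact convex set
$$\mathcal D=\overline B_1\times\{(z,p):\ e^{-N\ell}\le z\le e^{N\ell},\ |p|\le N\ell z\}.$$
On $\mathcal D$ the $C^2$ norm of $H$ is universally bounded. The term $p\otimes p/z$ cancels the negative term in \eqref{reg}, so
\begin{equation}\label{convex}
D_{p_lp_m}H\,\eta_l\eta_m\ge c|\eta|^2I\quad\text{ on }\mathcal D.
\end{equation}
Viscosity inequalities for $\mathcal W[v]$ are defined in the same way as for $W[u]$.

\begin{Theorem}\label{T4}
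Let $v$ be as above, $x,y\in B_{1/2}$ and $d=|x-y|$.
\begin{enumerate}
\item If $0\le\sigma_k(\mathcal W[v])\le\Lambda_1$, then $v\in C^1(B_{1/2})$ and $|Dv(x)-Dv(y)|\le Cd^\beta$, where $C$ depends also on $\Lambda_1$.
\item If $\sigma_k(\mathcal W[v])=h$ with $0<h\in C(\overline B_1)$, then
$$|Dv(x)-Dv(y)|\le Cd\exp\Big(2\theta\int_d^1\frac{w_{\log h}(r)}r\,dr\Big),$$
where $\theta$ is universal and $C$ depends also on a modulus of continuity of $\log h$.
\end{enumerate}
\end{Theorem}

Theorems \ref{T1} and \ref{T2} follow on taking $\Lambda_1=(Ne^{N\ell})^k\Lambda$ and $h=(Nv)^kf$. Indeed $Du=Dv/(Nv)$ and $w_{\log h}(r)\le w_{\log f}(r)+kN\ell r$.

\subsection{Chords and Weights}

A {\sl triple} consists of distinct points $x_1,x_2\in\overline B_1$ and a point $x_0$ of the open segment between them. We write
\begin{gather*}
x_1=x_0-a\xi,\qquad x_2=x_0+b\xi,\qquad|\xi|=1,\qquad a,b>0,\\
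r=a+b,\qquad t=ab,\qquad\lambda_1=\frac br,\qquad\lambda_2=\frac ar,\qquad\kappa=\frac ab+\frac ba\ge2.
\end{gather*}
Then $x_0=\lambda_1x_1+\lambda_2x_2\in B_1$ and $t\le r^2/4\le1$. The height of the chord above the graph is
$$G=\lambda_1v(x_1)+\lambda_2v(x_2)-v(x_0).$$
Since $v$ is Lipschitz and $\lambda_1a+\lambda_2b=2t/r\le\sqrt t$, we have
\begin{equation}\label{lip}
G\le Ct/r\le C\sqrt t.
\end{equation}
To localize we use $\zeta(x)=(1-|x|^2)^{-2}\ge1$. It satisfies $|D\zeta|\le C\zeta^{3/2}$ and $|D^2\zeta|\le C\zeta^2$.

Let $L\ge1$. We call $\varphi\in C[0,1]\cap C^2(0,1]$ a {\sl weight of size $L$} if $\varphi(0)=0$ and, on $(0,1]$,
\begin{equation}\label{weight}
\varphi'\ge L,\qquad\varphi\le4t\varphi',\qquad\frac{t^{1/4}}3\le\vartheta_\varphi(t):=-\frac{t\varphi''(t)}{\varphi'(t)}\le1.
\end{equation}
A weight is concave, so $\varphi\ge t\varphi'$. We say that $\varphi$ {\sl touches} at a triple if $G\le\zeta(x_0)\varphi(t)$ for all triples, with equality at the given one.

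\begin{Lemma}\label{L2}
Let $\varphi_0$ be a weight of size $L$ with $\vartheta_{\varphi_0}\le3/4$. Suppose that $G>\zeta(x_0)\varphi_0(t)$ for some triple. Then there is a weight $\varphi$ of size $L$, with $\varphi'\ge\varphi_0'$ and $\vartheta_\varphi\ge\vartheta_{\varphi_0}$, which touches at some triple.
\end{Lemma}

\begin{proof}
Let $\epsilon>0$ be the supremum over all triples of
$$\frac{G-\zeta(x_0)\varphi_0(t)}{\zeta(x_0)\,t^{1/4}}.$$
By \eqref{lip} this quotient is at most $Ct^{1/4}/\zeta(x_0)$. So $\epsilon$ is finite, and along a maximizing sequence $1/t$ and $\zeta(x_0)$ stay bounded. Hence the supremum is attained. Take $\varphi=\varphi_0+\epsilon t^{1/4}$. The first two conditions in \eqref{weight} are clear, and $\vartheta_\varphi$ is a convex combination of $\vartheta_{\varphi_0}$ and $3/4$.
\end{proof}

\subsection{A Comparison Lemma}

The following lemma compares the equation at the three points of a touching triple. It gives two gains. The matrix $P$ comes from the concavity of the weight, and the multiple of $I$ comes from \eqref{convex}.

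\begin{Lemma}\label{L3}
There is a universal $L_0$ with the following property. Suppose that $h_-\le\sigma_k(\mathcal W[v])\le h_+$ in the viscosity sense, and that a weight $\varphi$ of size $L\ge L_0$ touches at a triple. Put
$$M=\zeta(x_0)\varphi'(t),\qquad\vartheta=\vartheta_\varphi(t).$$
Then $r\le C/L$, and there are $W_1,W_2\in\overline\Gamma_k$ and $P\ge0$ such that, with $\overline W=\lambda_1W_1+\lambda_2W_2$,
\begin{gather}
\sigma_k(W_i)\ge h_-(x_i),\qquad\tr\overline W\le C\kappa M,\qquad\tr P\ge c\kappa\vartheta M,\label{c1}\\
\sigma_k\big(\overline W+P+ctM^2I\big)\le h_+(x_0).\label{c2}
\end{gather}
\end{Lemma}

\begin{proof}
We write $\zeta$ for $\zeta(x_0)$ and $X[\eta]$ for $X\eta\cdot\eta$. Sums are over $i=1,2$.

\smallskip
{\sl (i) Position of the triple.} We have $M\ge L\zeta$ and $tM\le\zeta\varphi(t)=G\le Ct/r$. Therefore
\begin{equation}\label{small}
r\zeta\le C/L.
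\end{equation}
For large $L_0$ this gives $r\zeta\le1$ and $r<1-|x_0|$. In particular $x_1,x_2\in B_1$.

\smallskip
{\sl (ii) Regularization.} Use $\tau=(x_1,x_2,\lambda_2)$ as coordinates for triples, and let $\tau_*$ be the touching triple. Let $v^\delta$ and $v_\delta$ be the sup- and inf-convolutions of $v$ with kernel $|x-y|^2/(2\delta)$. The function
$$\Psi=\lambda_1v^\delta(x_1)+\lambda_2v^\delta(x_2)-v_\delta(x_0)-\zeta(x_0)\varphi(t)$$
is semiconvex near $\tau_*$, and $\Psi-|\tau-\tau_*|^4$ has local maxima tending to $\tau_*$ as $\delta\to0$. We make such a maximum strict by subtracting a small quadratic, and apply Jensen's lemma and Alexandrov's theorem \cite[Appendix]{CIL}. Each map $\tau\mapsto x_j$, $j=0,1,2$, is a submersion, so it pulls null sets back to null sets. We obtain triples $\tau_\delta\to\tau_*$ such that $v^\delta$ is twice differentiable at $x_1$ and $x_2$, $v_\delta$ is twice differentiable at $x_0$, and
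\begin{equation}\label{max}
\Psi=o(1),\qquad D\Psi=o(1),\qquad D^2\Psi\le o(1)I\qquad\text{ at }\tau_\delta.
\end{equation}
Here $o(1)$ refers to $\delta\to0$ with $\varphi$ and $\tau_*$ fixed.

Let $(p_j,X_j)$ be the gradient and Hessian of the respective convolution at $x_j$. By \cite[Lemma A.5]{CIL}, these are second order superjets ($j=1,2$) and a subjet ($j=0$) of $v$ at points $y_j=x_j+o(1)$. In (iii) and (iv), all quantities are evaluated at $\tau_\delta$ with $\delta$ small.

\smallskip
{\sl (iii) Variations of the triple.} Put $\mu=-\zeta\varphi''(t)=\vartheta M/t$. First move $x_2$ along $\xi$, keeping $x_0$ and $x_1$ fixed. We differentiate
$$\frac ra\Psi=v^\delta(x_0+b\xi)+\frac ba v^\delta(x_1)-\frac ra v_\delta(x_0)-\frac ra\zeta\varphi(ab)$$
once and twice in $b$. By \eqref{max},
$$p_2\cdot\xi=\frac{v(x_2)-v(x_1)}r+rM+o(1),\qquad X_2[\xi]\le2M-ra\mu+o(1).$$
Moving $x_1$ instead gives
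$$p_1\cdot\xi=\frac{v(x_2)-v(x_1)}r-rM+o(1),\qquad X_1[\xi]\le2M-rb\mu+o(1).$$
Since $(a^2+b^2)\mu=\kappa\vartheta M$, it follows that
\begin{gather}
(p_2-p_1)\cdot\xi=2rM+o(1),\label{jump}\\
\sum\lambda_iX_i[\xi]\le2M-\kappa\vartheta M+o(1).\label{ends}
\end{gather}

Next replace $x_0$ by $x_0+s\xi$, keeping $x_1$ and $x_2$ fixed. The chord is affine in $s$, and $t$ becomes $t+(b-a)s-s^2$. Hence
$$X_0[\xi]\ge2M+(b-a)^2\mu-2(b-a)\varphi'D\zeta\cdot\xi-\varphi D^2\zeta[\xi]-o(1).$$
Using $\varphi\le4t\varphi'$ and $t\zeta\le r^2\zeta\le r$, we get
\begin{equation}\label{middle}
X_0[\xi]\ge2M-CMr\zeta^{1/2}.
\end{equation}

Finally let $\rho_1=-a$, $\rho_2=b$ and $\eta,e\in\R^n$. Replace $x_0$ by $x_0+s\eta$ and $x_i$ by $x_i+s(\eta+\rho_ie)$. The points stay collinear, the $\lambda_i$ do not change, and $t$ becomes $t|\xi+se|^2$. The first derivative with $e=0$ gives
\begin{equation}\label{mean}
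\Big|\sum\lambda_ip_i-p_0\Big|=\varphi|D\zeta|+o(1)\le CtM\zeta.
\end{equation}
Since $\varphi''\le0$, the second derivative of $\zeta(x_0+s\eta)\varphi(t|\xi+se|^2)$ at $s=0$ is at most
$$\varphi D^2\zeta[\eta]+4t\varphi'|D\zeta||\eta||e|+2tM|e|^2.$$
Therefore
\begin{equation}\label{joint}
\sum\lambda_iX_i[\eta+\rho_ie]-X_0[\eta]\le CtM\big(\zeta|\eta|^2+|e|^2\big).
\end{equation}

\smallskip
{\sl (iv) The second order terms.} Note that $\lambda_1\rho_1^2=t\lambda_2$ and $\lambda_2\rho_2^2=t\lambda_1$. So \eqref{joint} with $\eta=0$ reads $\lambda_2X_1+\lambda_1X_2\le CMI$. For $i=1,2$, the subsolution property at $y_i$ and \eqref{P1} give
$$c|X_i|\le\tr(g^{-1}(y_i)X_i)+C\le\tr(g^{-1}(x_0)X_i)+Cr|X_i|+C.$$
By \eqref{small}, the term $Cr|X_i|$ can be absorbed when $L_0$ is large. Hence $\lambda_2|X_1|+\lambda_1|X_2|\le CM$, and consequently
\begin{equation}\label{size}
\sum\lambda_i|X_i|\le C\kappa M,\quad\sum\lambda_i|\rho_i||X_i|\le CrM,\quad\sum\lambda_i\rho_i^2|X_i|\le CtM.
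\end{equation}

Let $S_j=S(x_j)$. For $\nu\in\R^n$, take $\eta=S_0\nu$ and $e=\partial_\xi S(x_0)\nu$ in \eqref{joint}. Then $\eta+\rho_ie=S_i\nu+O(\rho_i^2|\nu|)$. By the last inequality of \eqref{size}, there is a universal $C_1$ such that
$$Q:=S_0X_0S_0-\sum\lambda_iS_iX_iS_i+C_1tM\zeta I\ge0.$$
Now take $\nu=S_0^{-1}\xi$, so that $S_i\nu=\xi+O(|\rho_i|)$. From \eqref{ends}, \eqref{middle} and the second inequality of \eqref{size},
$$Q[\nu]\ge\kappa\vartheta M-CMr\zeta^{1/2}.$$
We have $r^2=(\kappa+2)t\le2\kappa t$, so $r^{1/2}\le\kappa t^{1/4}\le3\kappa\vartheta$. By \eqref{small},
$$r\zeta^{1/2}=(r\zeta)^{1/2}r^{1/2}\le CL^{-1/2}\kappa\vartheta.$$
For large $L_0$ we conclude that $\tr Q\ge c_1\kappa\vartheta M$ with $c_1$ universal.

Put $P=(c_1\kappa\vartheta M/\tr Q)\,Q$, so that $0\le P\le Q$ and $\tr P=c_1\kappa\vartheta M$. Define $\tilde X_0$ by
\begin{equation}\label{X0}
S_0\tilde X_0S_0=\sum\lambda_iS_iX_iS_i-C_1tM\zeta I+P.
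\end{equation}
Then $\tilde X_0\le X_0$, so $(p_0,\tilde X_0)$ is also a subjet of $v$ at $y_0$.

The vectors $p_j$ and the matrices $X_1,X_2,P,\tilde X_0$ are bounded independently of $\delta$. We let $\delta\to0$ along a subsequence and keep the same letters for the limits. Put $Z_j=(x_j,v(x_j),p_j)\in\mathcal D$ and
$$W_i=S_iX_iS_i-H(Z_i)\quad(i=1,2),\qquad W_0=S_0\tilde X_0S_0-H(Z_0).$$
Both viscosity conditions are closed under limits. Thus $W_i\in\overline\Gamma_k$ and \eqref{c1} holds, the bound for $\tr\overline W$ coming from \eqref{size}. Moreover $\sigma_k(W_0)\le h_+(x_0)$ if $W_0\in\Gamma_k$.

\smallskip
{\sl (v) The lower order terms.} By \eqref{jump}, $|p_2-p_1|\ge2rM\ge2Lr$. The other components of $Z_2-Z_1$ are $O(r)$. For large $L_0$ and $0\le s\le1$, \eqref{convex} gives
\begin{align*}
\frac{d^2}{ds^2}H\big(Z_1+s(Z_2-Z_1)\big)&\ge\big(c|p_2-p_1|^2-Cr|p_2-p_1|-Cr^2\big)I\\
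&\ge cr^2M^2I.
\end{align*}
Let $\overline Z=\sum\lambda_iZ_i\in\mathcal D$. As $\lambda_1\lambda_2r^2=t$, we get
$$\sum\lambda_iH(Z_i)\ge H(\overline Z)+ctM^2I.$$
Also $|\overline Z-Z_0|\le CtM\zeta$, by \eqref{mean} and $0\le G\le4tM$. Inserting these in \eqref{X0}, we obtain
$$W_0\ge\overline W+P+(ctM^2-CtM\zeta)I.$$
Since $\zeta\le M/L$, the last coefficient is at least $ctM^2/2$ for large $L_0$. Hence $W_0\in\Gamma_k$, and \eqref{c2} follows from the monotonicity of $\sigma_k$.
\end{proof}

\subsection{Proof of Theorem \ref{T4}}

In each case we will find a weight $\varphi_0$ with $\vartheta_{\varphi_0}\le(1-\beta)/2$ such that
\begin{equation}\label{goal}
G\le\zeta(x_0)\varphi_0(t)\quad\text{ for all triples.}
\end{equation}
Suppose this is done, and let $m(s)=s\varphi_0'(s^2)$. Then $m(1)\ge1$ and
$$sm'(s)/m(s)=1-2\vartheta_{\varphi_0}(s^2)\in[\beta,1].$$
Inequality \eqref{goal} with $a=b$ gives \eqref{sd}, and $\tr\mathcal W[v]\ge0$ gives $\tr(g^{-1}D^2v)\ge-C$. By Lemma \ref{L1}, $v\in C^1(B_{1/2})$ and
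\begin{equation}\label{end}
|Dv(x)-Dv(y)|\le Cd\,\varphi_0'(d^2).
\end{equation}

\subsubsection{Step 1} We prove (1). Let
$$\gamma=\frac k{2k-1}=\frac{1+\beta}2,\qquad\varphi_0(t)=\frac L\gamma\,t^\gamma,\qquad L\ge L_0.$$
This is a weight of size $L$, with $\vartheta_{\varphi_0}=1-\gamma\in[\frac13,\frac12)$. Suppose \eqref{goal} fails. Lemma \ref{L2} gives a touching triple at which $M\ge Lt^{\gamma-1}$ and $\vartheta\ge1/3$. In Lemma \ref{L3} we then have $\overline W+P\in\overline\Gamma_k$ and $\tr(\overline W+P)\ge cM$. By \eqref{c2} and \eqref{P2},
$$\Lambda_1\ge cM(tM^2)^{k-1}\ge cL^{2k-1}t^{(2k-1)(\gamma-1)+k-1}=cL^{2k-1}.$$
This is false for $L$ large in terms of $\Lambda_1$. So \eqref{goal} holds for such $L$, and the right-hand side of \eqref{end} is $CLd^\beta$.

\subsubsection{Step 2} We prove (2). Write $w=w_{\log h}$. Consider first any weight of size $L\ge L_0$ which touches at a triple. In Lemma \ref{L3} we now have $W_1,W_2\in\Gamma_k$, because $h>0$. By \eqref{c1}, \eqref{c2}, \eqref{P3} and the concavity of $\log\sigma_k$,
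$$\log h(x_0)\ge\log\sigma_k(\overline W+P)\ge\sum\lambda_i\log h(x_i)+\log(1+c\vartheta).$$
Note that $\kappa$ and $M$ have cancelled. The function $w$ is nondecreasing and subadditive, so $w(s)\le(1+s/\sqrt t)\,w(\sqrt t)$. As $\lambda_1a+\lambda_2b\le\sqrt t$, we get
$$\log(1+c\vartheta)\le\lambda_1w(a)+\lambda_2w(b)\le2w(\sqrt t).$$
Since $\vartheta\le1$, there is a universal $\theta$ such that at every touching triple
\begin{equation}\label{rate}
\vartheta\le\theta\,w(\sqrt t).
\end{equation}

We choose a weight which violates \eqref{rate}. Let $\varphi_0(0)=0$ and
$$\varphi_0'(t)=L\exp\int_t^1\frac{\vartheta_0(s)}s\,ds,\qquad\vartheta_0(s)=\min\Big\{\frac13,\ s^{1/4}+\theta w(\sqrt s)\Big\}.$$
This is the continuous form of the product $\prod(1+\theta\mu_j)$ in \cite{JW,JZ}. We have $\vartheta_{\varphi_0}=\vartheta_0\le\frac13\le\frac{1-\beta}2$. Also $\varphi_0'(s)\le(t/s)^{1/3}\varphi_0'(t)$ for $s\le t$, whence $\varphi_0\le\frac32t\varphi_0'$. So $\varphi_0$ is a weight of size $L$.

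Fix $r_0>0$ with $r_0^{1/2}+\theta w(r_0)\le1/3$. Take $L\ge L_0$ so large that Lemma \ref{L3} gives $r\le r_0$. If \eqref{goal} failed, Lemma \ref{L2} would give a touching triple with $\sqrt t\le r_0$ and
$$\vartheta\ge\vartheta_0(t)=t^{1/4}+\theta w(\sqrt t),$$
contradicting \eqref{rate}. Hence \eqref{goal} and \eqref{end} hold. Finally,
$$\varphi_0'(d^2)\le Le^4\exp\Big(2\theta\int_d^1\frac{w(s)}s\,ds\Big).$$
This completes the proof of Theorem \ref{T4}. \qed

\section{Applications}

Equation \eqref{eq} and conditions \eqref{H1}-\eqref{H2} keep their form under translations and dilations of $x$. So Theorems \ref{T1} and \ref{T2} apply in every ball, and by covering on every compact subset.

\subsection{Proof of Corollary \ref{C1}}

Part (1) follows from \eqref{main}. In the three cases we have, respectively, $\psi(d)=o(|\log d|)$, $2\theta\psi(d)\le\log|\log d|+C$ and $\psi(d)\le C$ as $d\to0$.

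For (2), all estimates are on compact subsets of $B_1$. By Theorem \ref{T1}, $u\in C^{1,\beta}$. As in \cite{JZ}, we may then regard the right-hand side as a function of $x$ alone. Indeed $u$ is a viscosity solution with right-hand side $f_u(x)=f(x,u(x),Du(x))\in C^{\alpha\beta}$. Theorem \ref{T2} gives $u\in C^{1,1}$. So $f_u\in C^\alpha$, and $A_u(x)=A(x,u(x),Du(x))$ is Lipschitz.

Almost everywhere, the equation holds and $W[u]$ lies in a fixed compact convex set $\mathcal K\subset\Gamma_k$. Let $F=\sigma_k^{1/k}$ and
$$\hat F(W)=\min_{Y\in\mathcal K}\tr(DF(Y)W).$$
Then $\hat F$ is concave and uniformly elliptic, and $\hat F=F$ on $\mathcal K$. The $C^{1,1}$ function $u$ solves
$$\hat F\big(S(D^2u-A_u)S\big)=f_u^{1/k}$$
almost everywhere, hence in the viscosity sense. The Evans-Krylov theorem and Caffarelli's perturbation theorem \cite[Theorems 6.6 and 8.1]{CC} give a $C^{2,\alpha'}$ estimate for some $\alpha'\in(0,\alpha]$.

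To reach $\alpha$, fix $\bar x$ and let $E=S(\bar x)DF(W[u](\bar x))S(\bar x)$, a constant positive definite matrix. Taylor's formula for $F$ on $\mathcal K$ gives
$$\big|\tr\big(E(D^2u(x)-D^2u(\bar x))\big)\big|\le C|x-\bar x|^{\alpha''},\qquad\alpha''=\min\{\alpha,2\alpha'\}.$$
By the pointwise Schauder estimate for the Poisson equation, $u$ is $C^{2,\alpha''}$ at $\bar x$, uniformly in $\bar x$. Thus $u\in C^{2,\alpha''}$. Finitely many repetitions give the $C^{2,\alpha}$ estimate. For smooth data, higher regularity follows from the linear theory. \qed

\subsection{Proofs of Theorem \ref{T3} and Corollary \ref{C2}}

We quote the following results, for $n\ge3$ and in our notation.
\begin{enumerate}
\item[(a)] Every locally Lipschitz viscosity solution of \eqref{conf} on Euclidean $\R^n$ with $K=0$ is constant \cite{Li}.
\item[(b)] Every continuous viscosity solution of \eqref{conf} on a Euclidean domain with $K=1$ is locally Lipschitz \cite{LNW1}.
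\item[(c)] Corollary \ref{C2}(1) holds for $C^2$ solutions with $W[u]\in\Gamma_k$ \cite{LL}.
\item[(d)] Let $(\mathcal M,g)$ and $k$ be as in Corollary \ref{C2}(2). For smooth $K>0$, equation \eqref{conf} has a smooth solution with $W[u]\in\Gamma_k$ \cite{GV}. Every smooth $u$ with $W[u]\in\Gamma_k$ satisfies $\max u-\min u\le C(\mathcal M,g,k)$ \cite{TW}.
\end{enumerate}

\begin{proof}[Proof of Theorem \ref{T3}]
By Theorem \ref{T1}, $u\in C^1(B_1)$. We claim that
\begin{equation}\label{grad}
(\tfrac34-|x|)|Du(x)|\le C(n,k,g,\Lambda)\quad\text{ in }B_{3/4}.
\end{equation}
We argue by blow-up, as in \cite{Li}. If the claim fails, there are solutions $u_j$ for which the maximum of the left-hand side, attained at $x_j$, tends to infinity. Put $R_j=|Du_j(x_j)|$ and
$$\tilde u_j(y)=u_j(x_j+y/R_j)-u_j(x_j),\qquad g_j(y)=g(x_j+y/R_j).$$
Then $|D\tilde u_j(0)|=1$. Moreover $|D\tilde u_j|\le2$ on the balls $|y|\le\frac12R_j(\frac34-|x_j|)$, which exhaust $\R^n$. With background metric $g_j$ we have
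$$0\le\sigma_k(W[\tilde u_j])\le\Lambda R_j^{-2k}.$$
Along a subsequence, $g_j$ converges locally smoothly to a constant metric. By Theorem \ref{T1}, a further subsequence of $\tilde u_j$ converges in $C^1_{loc}$. The limit is a nonconstant Lipschitz viscosity solution of \eqref{conf} with $K=0$. After a linear change of variables this contradicts (a), and \eqref{grad} is proved.

The left-hand side of \eqref{conf} does not change when a constant is added to $u$. By \eqref{grad}, we can apply Theorems \ref{T1} and \ref{T2} in $B_{5/8}$ to $u-u(0)$, with $f(x)=K(x)e^{-2ku(x)}$. The first gives the $C^\beta$ bound for $Du$. The second gives the bound for $D^2u$, because
$$w_{\log f}(r)\le[\log K]_{C^\alpha}r^\alpha+Cr$$
in that ball. Corollary \ref{C1}(2) gives $u\in C^{2,\alpha}_{loc}$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{C2}]
In (1), $u$ is locally Lipschitz by (b) and smooth by Corollary \ref{C1}(2). So (c) applies.

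For (2), take smooth $K_j\to K$ uniformly, with $\log K_j$ bounded in $C^\alpha$. Let $u_j$ be the solutions given by (d). We have $K_je^{-2ku_j}\ge\sigma_k(g^{-1}\Sch_g)$ at a minimum point of $u_j$, and the reverse inequality at a maximum point. Thus $\min u_j\le C$ and $\max u_j\ge-C$, and (d) gives $|u_j|\le C$. By Theorem \ref{T3} and Corollary \ref{C1}(2), the $u_j$ are bounded in $C^{2,\alpha}(\mathcal M)$. A subsequence converges in $C^2$ to a $C^{2,\alpha}$ solution $u$, and $W[u]\in\Gamma_k$ because $K>0$.
\end{proof}

\subsection{Optimality of the Exponent}

We smooth a corner across a thin layer; compare \cite{Liu} for the Monge-Amp\`ere case. Let $g$ be Euclidean and $A=\frac12|p|^2I-p\otimes p$, which is the case of \eqref{conf} when $n\ge3$. For $v=e^u$,
$$v\,W[u]=D^2v-\frac{|Dv|^2}{2v}I.$$
Fix a smooth even convex function $\chi$ on $\R$ with $\chi(s)=|s|$ for $|s|\ge1$. Then $|\chi'|\le1$ and $0\le\chi-s\chi'\le1$. For $0<\epsilon<1$ let
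$$\delta=\epsilon^{2k-1},\qquad s=\frac{x\cdot e_1}\delta,\qquad v=2+\frac{\epsilon^2}4|x|^2+\epsilon\delta\chi(s).$$
In $B_1$ we have $2\le v\le4$ and $|Dv|\le2$. A direct computation gives
$$v\,W[u]=\mu I+\frac\epsilon\delta\chi''\,e_1\otimes e_1,\qquad\mu=\frac{\epsilon^2}{2v}\big(2-\chi'^2+\epsilon\delta(\chi-s\chi')\big)\in(0,\epsilon^2].$$
So $W[u]$ is positive definite, and
$$0<v^k\sigma_k(W[u])=\binom nk\mu^k+\binom{n-1}{k-1}\mu^{k-1}\frac\epsilon\delta\chi''\le C,$$
with $C$ independent of $\epsilon$. On the other hand,
$$|Du(\delta e_1)-Du(0)|\ge\frac\epsilon4=\frac{\delta^\beta}4.$$
Letting $\epsilon\to0$ shows that $\beta$ cannot be increased in Theorems \ref{T1} and \ref{T3}.

\end{document}
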